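\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{summary}{Theorem (Summary)}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
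\newcommand{\cW}{\mathcal W}
\newcommand{\fd}{\mathfrak d}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the Sobolev stability threshold of 3D Couette flow\\ in a generic direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 3D Navier--Stokes equations with viscosity $\nu$ on $\T^2\times\R$, near the Couette flow $(y\omega,0)$ in a horizontal direction $\omega$. When $\omega$ is parallel to a side of the periodic box, the lift-up effect limits stability to perturbations of size $\nu$. We prove that for almost every $\omega$ the Sobolev transition threshold is instead exactly $2/3$. If $\omega$ satisfies a Diophantine condition, then perturbations of size $c_0\nu^{2/3}$ in a fixed Sobolev space give global solutions, which return to the Couette flow with inviscid damping and enhanced dissipation. Conversely, for every $\gamma<2/3$ and every $N$ there are perturbations of size $\nu^\gamma$ in $H^N$ whose horizontal gradient becomes large in $L^2$ and almost of order one in $L^\infty$. The stability proof adapts an idea of Liss, who used an irrationally tilted magnetic field to exchange transient growth for a loss of derivatives. We tilt the flow itself and need no external force. The instability is of Kelvin--Helmholtz type and takes place in the thin layers produced by the mixing.
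\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Problem statement and background}

We study the incompressible Navier--Stokes equations
\[
\partial_t\tilde u+\tilde u\cdot\nabla\tilde u+\nabla\tilde p=\nu\Delta\tilde u,\qquad \nabla\cdot\tilde u=0,
\]
for $(x,y)\in\T^2\times\R$, where $\T=\R/2\pi\Z$ and $\nu\in(0,1]$ is the inverse Reynolds number. We call $x$ the horizontal variable and $y$ the vertical one. Each unit vector $\omega\in\R^2$ gives a stationary Couette flow $(y\omega,0)$. The perturbation $u=\tilde u-(y\omega,0)$ solves
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tu+y\,\omega\cdot\nabla_xu+u_3(\omega,0)+u\cdot\nabla u+\nabla p=\nu\Delta u,\\
\nabla\cdot u=0,\qquad u(0)=u_{\rm in}.
\end{cases}
\end{equation}

Couette flow has no unstable eigenvalue at any Reynolds number, yet it becomes turbulent in experiments. The accepted explanation is that its basin of attraction shrinks as $\nu\to0$. Finding the rate is the transition threshold problem \cite{TTRD,BGMrev}, which we state as follows.
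\begin{quote}
\textbf{(Q)} \emph{Given norms $X_i$ and $X_f$, find the infimum $\gamma(X_i,X_f)$ of the exponents $\gamma$ with the following property. For small $\nu$, all solutions with $\|u_{\rm in}\|_{X_i}\le\nu^\gamma$ are global and converge to zero in $X_f$, and $\sup_t\|u(t)\|_{X_f}\to0$ as $\nu\to0$, uniformly over these solutions.}
\end{quote}

The rigorous work on (Q) in this domain takes $\omega=(1,0)$. There are then many perturbations that are constant along the stream. The shear does not mix them, and the \emph{lift-up effect} \cite{EP} amplifies them by a factor $\nu^{-1}$. The same happens whenever $\omega$ has rational slope. These directions form a null set, however. Boxes tilted with respect to the stream are also used in simulations of transition \cite{BT}. Our aim is to answer (Q) for a typical direction $\omega$.

\subsection{Previous work}

Let $\omega=(1,0)$. Bedrossian, Germain and Masmoudi proved $\gamma\le1$ for Gevrey data \cite{BGM1} and $\gamma\le3/2$ for Sobolev data \cite{BGM}, with high regularity bounds in coordinates that follow the shear. Wei and Zhang \cite{WZ} proved $\gamma\le1$ for $H^2$ data. Chen, Wei and Zhang \cite{CWZ} obtained the same exponent in a channel with walls. The lift-up effect is the obstruction to going below $1$. The exponent $2/3$ appears in \cite{BGM2}, where Gevrey solutions of size $\epsilon\les\nu^{2/3+\delta}$ are followed up to times of order $1/\epsilon$. By then they have in general left the Couette flow. In two dimensions there is no lift-up effect, and $\gamma\le1/3$ for Sobolev data \cite{MZ,WZ2}.

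Additional forces can weaken the lift-up effect. Liss \cite{Liss} considered a conducting fluid in a strong magnetic field of Diophantine direction, and proved high regularity bounds for Sobolev data of size $\nu$. Rational field directions are treated in \cite{WXZ}. With stable stratification, an exponent below $1$ was obtained in \cite{CZDZW}. We know of no earlier threshold result for \eqref{eq:NS} with irrational $\omega$.

\subsection{Summary of main result}

Define the \emph{profile} of $u$ by $U(t,X,Y)=u(t,X+tY\omega,Y)$. The precise statements are given in Sec.~\ref{sec:results}, after the linear theory.

\begin{summary}
For almost every $\omega$, every sufficiently large $N$ and every $1\le\sigma<N-4$,
\[
\gamma(H^{N+4},H^\sigma)=2/3,
\]
where the final norm is taken on the profile.
\end{summary}

\subsection{Brief discussion of results and ideas of the proof}

The starting point is taken from \cite{Liss}. There an irrational tilt keeps the Alfv\'en frequency of every horizontal mode away from zero, and the resulting small divisors are paid for with derivatives. The highest norm is allowed to grow in time, and the sharp behavior is recovered in lower norms. Here the small divisor is the rate $\omega\cdot k$ at which the shear mixes the mode $k$. A Diophantine condition turns the lift-up effect into a loss of derivatives that is uniform in $\nu$.

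This loss cannot be iterated, so the highest norm must avoid it. Our main new tool is a pair of weights for the Orr--Sommerfeld and Squire variables that measure the lift-up accumulated during the time $\nu^{-1/3}$. With these weights every nonlinear term costs at most $\nu^{-2/3}$, times a power of $1+\nu^{1/3}t$. That power is compensated by the decay of a low norm. We also use bounded multipliers of the kind introduced in \cite{BGM}, summed over neighboring modes as in \cite{WZ2}.

The matching instability starts from a single sheared wave, an exact solution of the type studied in \cite{CC}. Mixing turns it into a stack of thin layers. Perturbations with $k$ almost orthogonal to $\omega$ do not feel the mixing, and they see these layers as a Kolmogorov flow. We combine the instability of that flow \cite{MS,FSV} with standard arguments for slowly varying systems \cite{Cop} and with Grenier's construction of approximate solutions \cite{Gre}.

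\subsection{Notations and conventions}

We put $\jap{z}=\max(1,|z|)$. Implicit constants never depend on $\nu$ or $t$. Frequencies are denoted by $\zeta=(k,\eta)\in\Z^2\times\R$. Integrals in $\zeta$ include the sum in $k$, and the Fourier transform is normalized to turn products into convolutions. The horizontal average of $U$ is $U_0$, and $U_{\neq}=U-U_0$. We write $U=(v,w)$, with $v=(v_1,v_2)$ horizontal and $w$ vertical. Finally,
\[
\kappa=\omega\cdot k,\qquad \xi_y=\eta-\kappa t,\qquad \xi=(k,\xi_y),\qquad \nabla_L=(\nabla_X,\partial_Y-t\,\omega\cdot\nabla_X),\qquad\Delta_L=\nabla_L\cdot\nabla_L,
\]
and $\PP$ is the orthogonal projection onto $\xi^\perp$.

\section{Linear effects}

The profile satisfies $\xi\cdot\hat U=0$, so that $w_0=0$, and
\begin{equation}\label{eq:prof}
(\partial_t+\nu|\xi|^2)\hat U+\hat w\,(\omega,0)-\frac{2\kappa\hat w}{|\xi|^2}\xi=-\PP\cN,
\end{equation}
where $\cN=(\cN_v,\cN_w)$ is the Fourier transform of $\nabla_L\cdot(U\otimes U)$. For $k\ne0$ we use the Orr--Sommerfeld and Squire variables
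\begin{equation}\label{eq:fa}
f=\frac{|\xi|^2}{|k|}\hat w,\qquad a=\frac{k^\perp\cdot\hat v}{|k|},\qquad\text{for which}\qquad|\hat U|^2=|a|^2+\frac{|f|^2}{|\xi|^2}.
\end{equation}
The linearized equations are
\[
(\partial_t+\nu|\xi|^2)f=0,\qquad(\partial_t+\nu|\xi|^2)a=-\frac{k^\perp\cdot\omega}{|\xi|^2}f.
\]

\subsection{Lift-up effect}

The transfer from $f$ to $a$ is measured by
\begin{equation}\label{eq:I}
I(t)=\int_0^t\frac{|k|}{|\xi(t')|^2}\,dt'\les\frac{t}{|\zeta|+|\kappa|t}.
\end{equation}
The inequality holds because $I\le t/|k|$ and $I\le\pi/|\kappa|$, while $I\le2t/|\eta|$ if $|\eta|\ge2|\kappa|t$. Thus linear growth persists for all time only when $\kappa=0$.

\subsection{Diophantine approximation}

From now on we assume that, for some $c>0$,
\begin{equation}\label{eq:D}
|\omega\cdot k|\ge c|k|^{-3}\qquad\text{for all }k\in\Z^2\setminus\{0\}.
\end{equation}
The directions that violate this for a given $k$ have measure $O(c|k|^{-4})$. Summing in $k$ and letting $c\to0$ shows that almost every $\omega$ satisfies \eqref{eq:D}. By \eqref{eq:I}, the lift-up effect then costs at most three derivatives.

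\subsection{Inviscid damping and enhanced dissipation}

Let $k\neq0$. From $|\kappa|t\le|\eta|+|\xi|\le2|\zeta||\xi|/|k|$ and \eqref{eq:D} we get $\jap t\les|\zeta|^3|\xi|$. Hence
\begin{equation}\label{eq:damp}
|\hat w|\les\jap t^{-2}|\zeta|^7|f|.
\end{equation}
Set
\[
T=\nu^{-1/3},\qquad P(t)=1+t/T,\qquad \ell=|k|+|\kappa|^{1/3}T.
\]
The viscous factor $\exp(-\nu\int|\xi|^2dt)$ decays at a rate comparable to $\nu\ell^2$. By \eqref{eq:D} we have $\ell\ges|k|+T/|k|$, so
\begin{equation}\label{eq:rate}
\nu\ell^2\ges T^{-1}|k|^{-2}+T^{-2}.
\end{equation}
The first term gives decay on the time scale $T$ at the price of derivatives. The second gives the slower rate $\nu^{2/3}$ with no loss.

\subsection{Secondary instability}

The following heuristic explains the exponent and is not used in the proofs. The variable $a$ undergoes no inviscid damping. A wave of amplitude $\epsilon$ therefore develops layers of thickness $1/t$ and shear $\epsilon t$. Their Kelvin--Helmholtz instability amplifies suitable modes by $\exp(c\epsilon t^2)$ until the layers diffuse at $t\approx T$. This factor is large when $\epsilon\gg T^{-2}=\nu^{2/3}$.

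\section{Statement of main results}\label{sec:results}

\begin{theorem}[Stability]\label{thm:stab}
There is a universal $N_0$ with the following property. Let $\omega$ satisfy \eqref{eq:D} and let $N\ge N_0$. Then there is $c_0=c_0(N,c)>0$ such that, if $\nu\in(0,1]$ and $u_{\rm in}$ is divergence free with
\[
\|u_{\rm in}\|_{H^{N+4}}=\epsilon\le c_0\nu^{2/3},
\]
the solution of \eqref{eq:NS} is global and its profile satisfies
\begin{subequations}
\begin{align}
\|U_{\neq}(t)\|_{H^\sigma}&\les\epsilon\,(1+\nu^{1/3}t)^{-(N-4-\sigma)/2}\qquad(0\le\sigma\le N),\label{eq:t1}\\
\|w(t)\|_{H^{N-7}}&\les\epsilon\jap t^{-2},\label{eq:t2}\\
\|U_0(t)\|_{H^N}&\les\epsilon.\label{eq:t3}
\end{align}
\end{subequations}
Moreover, $U_0(t)\to0$ in $H^\sigma$ as $t\to\infty$ for every $\sigma<N$.
\end{theorem}

\begin{theorem}[Instability]\label{thm:inst}
Let $\omega$ satisfy \eqref{eq:D}, let $\gamma<2/3$ and $N\ge3$, and let $\delta\in(0,1/3)$ be so small that $(3+\delta)\gamma<2-2\delta$. For every sufficiently small $\nu$ there are a smooth divergence free $u_{\rm in}$ with $\|u_{\rm in}\|_{H^N}\le\nu^\gamma$ and a time $t_*\le\nu^{-1/3}$ such that the solution of \eqref{eq:NS} is smooth on $[0,t_*]$ and
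\[
\|\nabla_xu(t_*)\|_{L^2}\ge\nu^{-\delta/7},\qquad\|\nabla_xu(t_*)\|_{L^\infty}\ge\nu^{\delta/2}.
\]
\end{theorem}

The functions $\nabla_xu$ and $\nabla_XU$ have the same Lebesgue norms, so the two theorems give the summary stated in the introduction. Rescaling time and velocity in Theorem~\ref{thm:stab} gives a result for large data.

\begin{corollary}
Let $\omega$ satisfy \eqref{eq:D} and let $A\ge1$. The Navier--Stokes equations with viscosity $1$ and initial velocity $(Ay\omega,0)+u_{\rm in}$ have a global regular solution whenever $u_{\rm in}$ is divergence free and $\|u_{\rm in}\|_{H^{N_0+4}}\le c_0A^{1/3}$. In particular, this holds for any fixed such $u_{\rm in}\in H^{N_0+4}$ once $A$ is large.
\end{corollary}

\begin{remark}
In Theorem~\ref{thm:stab} the horizontal gradient remains $O(\nu^{2/3})$. In Theorem~\ref{thm:inst} it comes within an arbitrarily small power of $\nu$ of the background shear. Its $L^2$ norm exceeds $1$ because the disturbance occupies a wide range of $y$. We make no claim about the solution after the time $t_*$, and we have not tried to minimize $N_0$.
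\end{remark}

\section{Preliminaries and outline of the proof}\label{sec:prelim}

Theorem~\ref{thm:stab} is proved in Secs.~\ref{sec:prelim}--\ref{sec:low}, where constants may depend on $N$ and $c$. Theorem~\ref{thm:inst} is proved independently in Sec.~\ref{sec:inst}.

On bounded time intervals $|\xi|$ and $|\zeta|$ are comparable, so the usual local theory for the Navier--Stokes equations applies to \eqref{eq:prof}. Divergence free data in $H^s$, $s\ge2$, give a unique solution that is continuous in $H^s$ and smooth for $t>0$. It continues as long as its $H^2$ norm stays bounded.

\subsection{Reformulation of the equations}

For $k\ne0$, equation \eqref{eq:prof} is equivalent to
\begin{align}
(\partial_t+\nu|\xi|^2)f&=-\frac{i}{|k|}\Big[(|k|^2-\xi_y^2)\,k\cdot\widehat{vw}+|k|^2\xi_y\,\widehat{w^2}-\xi_y\,(k\otimes k):\widehat{v\otimes v}\Big],\label{eq:f}\\
(\partial_t+\nu|\xi|^2)a&=-\frac{k^\perp\cdot\omega}{|\xi|^2}f-\frac{k^\perp\cdot\cN_v}{|k|},\qquad \cN_v=i\,\widehat{v\otimes v}\,k+i\xi_y\,\widehat{vw}.\label{eq:a}
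\end{align}
For $k=0$ it reads $(\partial_t+\nu\eta^2)\hat v=-\cN_v=-i\eta\,\widehat{vw}$.

\subsection{Fourier multiplier norm}

\subsubsection{The lift-up weights}

Define
\[
m=1+\frac{|\zeta|^2}{T^2\jap k},\qquad\text{and for $k\neq0$,}\qquad
\Theta=1+\frac{T}{|\zeta|+|\kappa|T},\qquad\rho=\frac{m|k|}{P^2\Theta|\xi|^2}.
\]
We put $\rho=0$ when $k=0$. The weight $\Theta$ is modeled on $I(T)$. The weight $m$ prevents a loss of derivatives in the transfer from $a$ to $f$. The weighted unknown is
\[
W=(F,G)=(\Theta f,\ P^{-2}ma)\quad(k\ne0),\qquad W=m\hat v\quad(k=0).
\]
With this choice the lift-up term in $\partial_tG$ has modulus at most $\rho|F|$.

\begin{lemma}\label{lem:w}
We have $m(\zeta)\les\jap{\zeta-\zeta'}^3m(\zeta')$. For $k\ne0$,
\begin{gather}
\Theta\les|k|^3,\qquad\Theta|\xi|\le|\xi|+PT,\qquad m\les P^2|k|+|\xi|^2/T^2,\label{eq:w1}\\
\frac{\Theta(k,\eta)}{\Theta(k,\eta')}\les\jap{\eta-\eta'},\qquad\frac{\rho(t,k,\eta)}{\rho(t,k,\eta')}\les\jap{\eta-\eta'}^6,\label{eq:w2}\\
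|\partial_\eta\log\Theta|+|\partial_\eta\log m|+|\partial_\eta\log\rho|\les|k|^{-1},\qquad\int_0^\infty\rho\,dt\les1.\label{eq:w3}
\end{gather}
\end{lemma}

\begin{proof}
The pointwise bounds follow from the definitions, using \eqref{eq:D}, $|\xi-\zeta|=|\kappa|t$ and $|\xi|,|\zeta|\ge|k|\ge1$. For the integral, $|\zeta|^2\les|\xi|^2+\kappa^2t^2$ gives
\[
\rho\les\frac{I'(t)}{P^2\Theta}+\frac1{T^2P^2}+\frac{\kappa^2}{|\xi|^2}.
\]
By \eqref{eq:I} we have $I\les P\Theta$, so an integration by parts bounds the integral of the first term. The other two integrals are at most $1/T$ and $\pi|\kappa|/|k|$.
\end{proof}

\subsubsection{The bounded multiplier}

Let
\[
\Gamma(t,k,\eta)=\sum_{k'\ne0}\jap{k-k'}^{-4}\rho(t,k',\eta)+\frac{|\kappa|\ell}{\ell^2+\xi_y^2},\qquad M=\exp\Big(-\int_0^t\Gamma\,dt'\Big),
\]
where the last term of $\Gamma$ is omitted for $k=0$.

\begin{lemma}\label{lem:M}
We have $M\approx1$, $\rho\le\Gamma$ and $\rho(t,\zeta')\les\jap{\zeta-\zeta'}^{10}\Gamma(t,\zeta)$. For $k\ne0$ we also have $|\partial_\eta M|\les|k|^{-1}$ and
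\begin{equation}\label{eq:coer}
\nu|\xi|^2+\Gamma\ges T^{-1}|k|^{-2}+T^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
The last term of $\Gamma$ has time integral at most $\pi$, and its logarithmic derivative in $\eta$ is at most $1/\ell$. All claims except \eqref{eq:coer} now follow from Lemma~\ref{lem:w} and $|k'|^{-1}\les\jap{k-k'}|k|^{-1}$. If $|\xi|\ge\ell/2$, then $\nu|\xi|^2\ges\nu\ell^2$. Otherwise $|k|<\ell/2$, so $|\kappa|\ge\nu\ell^3/8$ and $\Gamma\ges\nu\ell^2$. We conclude with \eqref{eq:rate}.
\end{proof}

\subsection{Bootstrap argument}

We use a high norm, which includes the zero mode, and a low norm, which does not:
\[
\cW_\hi=\jap\zeta^NMW,\qquad\cW_\lo=\mathbf 1_{k\ne0}MW.
\]
For either subscript, let
\[
E=\|\cW\|_{L^2}^2,\qquad D=\|(\nu|\xi|^2+\Gamma)^{1/2}\cW\|_{L^2}^2.
\]
At $t=0$ we have $|W|\les\jap\zeta^4|\hat U|$, so $E_\lo(0)\le E_\hi(0)\le C_\hi^2\epsilon^2$ for a constant $C_\hi$. The bootstrap hypotheses are
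\begin{equation}\label{eq:boot}
E_\hi(t)\le4C_\hi^2\epsilon^2,\qquad E_\lo(t)\le4C_\lo^2\epsilon^2P^{-N}.
\end{equation}

\begin{proposition}\label{prop:boot}
For $N\ge N_0$ there are $C_\lo\ge C_\hi$ and $c_0>0$ such that, if $\epsilon\le c_0T^{-2}$ and \eqref{eq:boot} holds on $[0,t_1]$, then it holds there with $4$ replaced by $2$.
\end{proposition}

\subsection{Estimates following from the bootstrap hypotheses}

Interpolating in \eqref{eq:boot} gives
\begin{equation}\label{eq:interp}
\|\mathbf 1_{k\ne0}\jap\zeta^\sigma W\|_{L^2}\les C_\lo\,\epsilon P^{-(N-\sigma)/2},\qquad0\le\sigma\le N.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stab}, given Proposition~\ref{prop:boot}]
By continuity, \eqref{eq:boot} holds as long as the solution exists. Since $|\hat U|\les P^2|W|$ for $k\ne0$ and $|\hat U|\le|W|$ for $k=0$, we obtain \eqref{eq:t1}, \eqref{eq:t3} and global existence. The bound \eqref{eq:t2} follows from \eqref{eq:damp}. Finally, $v_0$ solves a heat equation on $\R$ with source $-\partial_Y(vw)_0\in L^1_tL^2$. Hence it tends to zero in $L^2$, and by interpolation in $H^\sigma$ for $\sigma<N$.
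\end{proof}

\section{High norm energy estimates}\label{sec:high}

In this section $b$ denotes a universal exponent, independent of $N$, which we enlarge finitely many times. Put
\[
\mathcal X(t)=P^b\|\mathbf 1_{k\ne0}\jap\zeta^bW\|_{L^1},\qquad\mathcal X_0(t)=\|\jap\eta^b\hat v_0\|_{L^1}.
\]
The lift-up term satisfies $\rho|F||G|\le\frac12\Gamma|W|^2$, and the derivative of $P^{-2}$ has a good sign. So for both norms
\begin{equation}\label{eq:en0}
\frac{d}{dt}E+D\le2\,\mathrm{NL},
\end{equation}
where NL is the contribution of the quadratic terms.

We write $\zeta=\zeta'+\zeta''$ and use primes for quantities evaluated at $\zeta'$ or $\zeta''$. Let $\mathcal I(\zeta',\zeta'')$ be the symmetrized integrand in the convolution that gives the nonlinear part of $\partial_tW(\zeta)$. It vanishes if $k'=k''=0$.

\subsection{Interactions with a nonzero mode}

We write $\mathcal A\lea\mathcal A'$ if $\mathcal A\les(P\jap{\zeta''})^b\mathcal A'$. The following is the main estimate.

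\begin{lemma}\label{lem:bil}
If $k''\ne0$, then
\[
|\mathcal I(\zeta',\zeta'')|\lea T^2\big(\nu|\xi'|^2+\rho'+T^{-1}+\jap t^{-2}\big)|W'||W''|.
\]
\end{lemma}

\begin{proof}
When $k'=0$, we let $a'$ stand for $\hat v'$ and omit all terms that contain $f'$ or $\hat w'$. Put $Z=|\xi'|+T$. Since
\[
Z\le Z^2/T\les T^2(\nu|\xi'|^2+T^{-1}),
\]
factors of size $Z$ or $Z^2/T$ are admissible. By \eqref{eq:fa} and \eqref{eq:damp},
\[
|\hat U''|\lea|W''|,\qquad|\xi''||\hat w''|\le|W''|,\qquad|\hat w''|\lea\jap t^{-2}|W''|,\qquad|\xi''|\lea T.
\]
We also have $|\xi|\lea Z$, $m\lea m'$, $\jap k\lea\jap{k'}\lea\jap k$, and $m'|a'|+\Theta'|f'|\lea|W'|$. If $k'\ne0$, then $|\xi|\le2|\xi'||\xi''|$, so
\begin{equation}\label{eq:wlow}
|\xi||\hat w''|\les|\xi'||W''|.
\end{equation}

\emph{The equation for $F$.} Here $k\ne0$, and $\Theta|\xi|\lea Z$ by \eqref{eq:w1}. By \eqref{eq:f}, it is enough to bound
\[
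\mathcal I_1=Z|\xi||\hat w'||\hat U''|,\qquad\mathcal I_2=Z|k\cdot\hat v'||\hat U''|,\qquad\mathcal I_3=Z|\xi||\hat w''|\frac{|k\cdot\hat v'|}{|k|}.
\]
For the first term, the definition of $\rho$ gives
\[
\mathcal I_1\lea Z^2\frac{|k'|}{|\xi'|^2}|f'||W''|\lea\big(|k'|+T^2\rho'\big)|W'||W''|.
\]
For the other two we use incompressibility in the form $k\cdot\hat v'=k''\cdot\hat v'-\xi_y'\hat w'$. It yields
\[
|k\cdot\hat v'|\lea|a'|+\frac{|k'|}{|\xi'|}|f'|.
\]
Hence $\mathcal I_2\lea Z|W'||W''|$. The part of $\mathcal I_3$ containing $f'$ obeys the same bound, by \eqref{eq:wlow}. For the part containing $a'$, note that $Z^2\les T^2+|\zeta'|^2+|k'|^2t^2$ and $\jap{k'}m'=\jap{k'}+|\zeta'|^2/T^2$. That part is therefore
\[
\lea\frac{Z^2}{\jap t^2\jap{k'}m'}|W'||W''|\les\big(T^2\jap t^{-2}+|k'|\big)|W'||W''|.
\]

\emph{The equations for $G$ and for the zero mode.} By the formula for $\cN_v$ in \eqref{eq:a}, it is enough to bound
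\[
m'\Big(|k||\hat U'||\hat U''|+|\xi||\hat w''||\hat U'|+|\xi||\hat w'||\hat U''|\Big).
\]
We insert $|\hat U'|\le|a'|+|f'|/|\xi'|$. The terms containing $a'$ are $\lea Z|W'||W''|$. By \eqref{eq:wlow} and \eqref{eq:w1}, those containing $f'$ are
\[
\lea\Big(|k'|+\frac{|\xi'|^2}{T^2}\Big)\Big(1+\frac{T|k'|}{|\xi'|^2}\Big)|f'||W''|\les\frac{Z^2}{T}|W'||W''|.\qedhere
\]
\end{proof}

Let $\mathcal K=\nu|\xi|^2+\Gamma+T^{-1}+\jap t^{-2}$. The bracket in Lemma~\ref{lem:bil} is at most $\mathcal K'$. It is also $\lea\mathcal K$, by Lemma~\ref{lem:M} and $|\xi'|\lea|\xi|+T$. It is therefore $\lea(\mathcal K\mathcal K')^{1/2}$. If $|\zeta''|\le|\zeta'|$, then $\jap\zeta^N\les\jap{\zeta'}^N$. By Young's inequality, the pairs with $|\zeta''|\le|\zeta'|$ and $k''\ne0$ contribute to NL at most
\begin{equation}\label{eq:NL1}
CT^2\mathcal X\Big(D+\big(T^{-1}+\jap t^{-2}\big)E\Big).
\end{equation}

\subsection{Interactions with the zero mode}\label{sec:zero}

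It remains to treat the pairs with $k''=0$, $k'=k\ne0$ and $|\eta''|\le|\zeta'|$. The zero mode does not decay on the time scale $T$, so no power of $P$ may be lost here. Since $k\cdot\hat v'=-\xi_y'\hat w'$, the integrands in \eqref{eq:f} and \eqref{eq:a} reduce to
\begin{equation}\label{eq:zm}
-i(k\cdot\hat v'')f'+i(\eta'')^2\,\frac{k\cdot\hat v''}{|k|}\,\hat w'\qquad\text{and}\qquad-i(k\cdot\hat v'')a'-i\eta''\,\frac{k^\perp\cdot\hat v''}{|k|}\,\hat w'.
\end{equation}

Consider first the terms containing $\hat w'$. We use $|\hat w'|\le|f'|$ and $P^{-2}m'|\hat w'|=\rho'|F'|$. By Lemma~\ref{lem:w}, their contribution to $\partial_tW$ is bounded by
\[
C\jap{\eta''}^b|\hat v''|\big(1+(\Gamma\Gamma')^{1/2}\big)|W'|.
\]

For the transport terms we use the skew-adjointness of $v_0\cdot\nabla_X$, that is,
\begin{equation}\label{eq:skew}
\Re\iint i\,(k\cdot\hat v'')\,\cW(\zeta')\cdot\overline{\cW(\zeta)}\,d\eta''\,d\zeta=0.
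\end{equation}
We add this identity to NL. On $|\eta''|>|\zeta'|$ we have $|k|\le|\eta''|$, so this part of \eqref{eq:skew} is at most $\mathcal X_0\|\mathbf 1_{k\neq0}\cW\|_{L^2}^2$. On $|\eta''|\le|\zeta'|$ we obtain a commutator with one of the weights $\mathcal A=\jap\zeta^NM\Theta$ or $\mathcal A=\jap\zeta^NMP^{-2}m$. Both satisfy $|\partial_\eta\mathcal A|\les\mathcal A/|k|$, and the factor $\jap\zeta^N$ varies by a bounded ratio from above between $\eta'$ and $\eta$. The mean value theorem then gives
\[
|k|\,|\mathcal A(k,\eta)-\mathcal A(k,\eta')|\les\jap{\eta''}^b\mathcal A(k,\eta').
\]
Altogether, using \eqref{eq:coer}, the interactions of this subsection contribute at most
\begin{equation}\label{eq:NL2}
C\mathcal X_0\big(\|\mathbf 1_{k\ne0}\cW\|_{L^2}^2+D\big)\les T^2\mathcal X_0D.
\end{equation}

\subsection{Improvement of the high norm bound}

We now fix $b\ge3$ and set $N_0=3b+6$. By \eqref{eq:boot}, and \eqref{eq:interp} with $\sigma=b+2$,
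\[
T^2\mathcal X\les C_\lo c_0P^{-2},\qquad T^2\mathcal X_0\les C_\lo c_0.
\]
If $C_\lo c_0$ is small enough, then \eqref{eq:en0}, \eqref{eq:NL1} and \eqref{eq:NL2} give
\begin{equation}\label{eq:en}
\frac{d}{dt}E+\frac12D\le\psi(t)E,\qquad\text{where }\psi\ge0\text{ and }\int_0^\infty\psi\,dt\le\log2.
\end{equation}
Thus $E_\hi\le2C_\hi^2\epsilon^2$.

\section{Low norm energy estimates}\label{sec:low}

Inequality \eqref{eq:en} also holds for $(E_\lo,D_\lo)$. Indeed, pairs with $k',k''\ne0$ are ordered so that $|\zeta''|\le|\zeta'|$, and they give \eqref{eq:NL1}. In a pair containing the zero mode we always take $k''=0$ and argue as in Sec.~\ref{sec:zero}. The restriction $|\eta''|\le|\zeta'|$ was needed there only for the Sobolev weight, which is now absent.

By \eqref{eq:coer} and H\"older's inequality,
\[
D_\lo\ges T^{-1}\big\||k|^{-1}\cW_\lo\big\|_{L^2}^2\ge T^{-1}E_\lo^{1+1/N}E_\hi^{-1/N}.
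\]
Let $z=(C_\hi\epsilon)^{-2}\exp(-\int_0^t\psi)\,E_\lo$. Then $z(0)\le1$ and $\dot z\le-c_1T^{-1}z^{1+1/N}$, where $c_1\in(0,1]$ does not depend on $C_\lo$. Therefore
\[
z\le\Big(1+\frac{c_1t}{NT}\Big)^{-N}\le(N/c_1)^NP^{-N}.
\]
We take $C_\lo=(N/c_1)^{N/2}C_\hi$ and then choose $c_0$. This proves Proposition~\ref{prop:boot}, and with it Theorem~\ref{thm:stab}.\qed

\section{Instability above the threshold}\label{sec:inst}

Fix $\gamma$, $N$ and $\delta$ as in Theorem~\ref{thm:inst}. All asymptotic notation refers to $\nu\to0$. After a reflection we may assume that $\omega_1>0$.

\subsection{The primary wave}

Let $Q=\nu^{-1/(3+\delta)}$. Dirichlet's theorem gives integers $p$ and $1\le q\le Q$ with $|\omega\cdot(p,q)|\le1/Q$. By \eqref{eq:D}, $q\ges Q^{1/3}$. Put $k_*=\lfloor Q/q\rfloor(p,q)$, let $K$ be its second component, and define the time scale $\tau=|k_*|/\omega_1$. Then
\[
\tau\approx K\approx Q,\qquad\nu\approx\tau^{-3-\delta},\qquad|\omega\cdot k_*|\les\tau^{-1/3}.
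\]
We work on $0\le t\le2\tau$, with the parameters
\[
L=\tau^{4\delta},\qquad R=A\log\tau,\qquad\alpha=\frac{R}{\tau K},\qquad\Omega(t)=\frac{4\tau}{1+t}\ge1.
\]
The constant $A$ will be fixed in \eqref{eq:A}.

Take a Schwartz function $\chi$ with $0\le\chi\le1=\chi(0)$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Let $\Phi$ solve
\[
\partial_t\Phi=\nu\Delta_L\Phi,\qquad\Phi(0)=\chi(Y/L)\cos X_1.
\]
Since $\Phi$ does not depend on $X_2$, the field $\bar U=(0,\alpha\Phi,0)$ solves \eqref{eq:prof} exactly. The transform $\hat\Phi$ is supported in $\{k=(\pm1,0),\ |\eta|\le1/L\}$, and
\[
\|\hat\Phi(t)\|_{L^1}\les1,\qquad\|\hat\Phi(t)-\hat\Phi(0)\|_{L^1}\les\nu\tau^3\les\tau^{-\delta}.
\]

From now on $(v,w)$ denote the components of $V=U-\bar U$. With $S=V\cdot\nabla_L\Phi$, which involves only $v_1$ and $w$, we have
\begin{equation}\label{eq:lin}
(\partial_t+\nu|\xi|^2)\hat V+i\alpha k_2\widehat{\Phi V}+\hat w\,(\omega,0)+\alpha\hat S\,(0,1,0)-\frac{2\xi}{|\xi|^2}\big(\kappa\hat w+\alpha k_2\hat S\big)=\hat\cG.
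\end{equation}
Here $\cG=\cQ(V,V)$, where $\cQ(V,\tilde V)=-\PP\nabla_L\cdot(V\otimes\tilde V)$. We also regard \eqref{eq:lin} as a linear equation with a given source satisfying $\xi\cdot\hat\cG=0$. It then preserves the constraint $\xi\cdot\hat V=0$.

All our fields will have horizontal frequencies $k=jk_*+(n,0)$ with $j,n\in\Z$. We call the set of frequencies with a given $j$ a \emph{sector}. The linear equation preserves each sector. In sector $j$ we factor out $e^{ijk_*\cdot X}$ and view $V$ as a function of $(X_1,Y)$.

\subsection{A rough energy estimate}

The lift-up effect makes the streamwise velocity about $\tau$ times larger than the other components. We therefore use the variables and the norm
\[
h=\frac{v_1}{|k_*|},\qquad g=\frac{k_*\cdot v}{|k_*|},\qquad|(v,w)|_*^2=|h|^2+|g|^2+|w|^2.
\]
For $z\in\mathbb C^3$ we have $|z|_*\les|z|\les\tau|z|_*$. Moreover,
\begin{equation}\label{eq:basic}
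|(\omega,0)|_*\les\tau^{-1},\qquad\alpha|\hat S|\les\frac R\tau\,|\hat\Phi|*(|\hat h|+|\hat w|),\qquad(1+t)|\kappa|\les|\xi|+|\eta|.
\end{equation}
Next, $\xi\cdot(v,w)=|k_*|(jg+nh)+\xi_yw$. Since $\tau|j|\les|\xi|$ and $|n|\les|\kappa|+|j|$, it follows that $|\xi\cdot z|\les\Omega(|\xi|+|\eta|)|z|_*$. Thus $|\PP z|_*\les\Omega|z|_*$ if $|\eta|\le|\xi|$, while $|\PP z|_*\les\tau|z|_*$ always. Consequently,
\begin{equation}\label{eq:Q}
|\widehat{\cQ(V,\tilde V)}|_*\les\Omega^2\big(|\xi|+\tau|\eta|\mathbf 1_{|\eta|>|\xi|}\big)\,\big(|\hat V|_**|\hat{\tilde V}|_*\big).
\end{equation}

Define
\[
\varpi=\Omega^{C_1(1+\min(|\eta|,\tau^8))}(1+\eta^2)\Big(1+\frac{|k|^2}{\tau^2}\Big),\qquad\|V\|_\varpi=\big\|\varpi|\hat V|_*\big\|_{L^2},\qquad\fd=\nu|\xi|^2+\frac{1+|\eta|}{1+t}.
\]
For fixed $\nu$ the exponential factor is bounded, so $\|V\|_\varpi$ is finite for $V\in H^4$.

\begin{lemma}\label{lem:rough}
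There are $C_1$ and $C_2$, depending only on $\omega$ and $\chi$, such that for small $\nu$ the solutions of \eqref{eq:lin} satisfy
\[
\frac d{dt}\|V\|_\varpi^2+\|\fd^{1/2}V\|_\varpi^2\le\frac{C_2R}{\tau}\|V\|_\varpi^2+2\int\varpi^2|\hat V|_*|\hat\cG|_*\,d\zeta.
\]
\end{lemma}

\begin{proof}
If $|\eta|>\tau^8$, then $\nu|\xi|^2\ges\tau^{-6}\eta^2\ge\tau^2|\eta|$. Hence at all frequencies
\[
\nu|\xi|^2-\partial_t\log\varpi\ge\frac34\nu|\xi|^2+C_1\frac{1+|\eta|}{1+t}.
\]
By \eqref{eq:basic}, $|2\kappa\xi|_*/|\xi|^2\les(1+|\eta|)/(1+t)$. The corresponding term is absorbed if $C_1$ is large.

A shift by a frequency of $\Phi$ changes $\varpi$ by a factor $1+O\big(L^{-1}\log\tau+(\tau+|k|)^{-1}\big)$. By \eqref{eq:basic}, the lift-up term and the terms containing $S$ thus contribute $O(R/\tau)\|V\|_\varpi^2$.

The operator $\alpha\Phi\partial_{X_2}$ is skew-adjoint and preserves $k_2$. Its commutator with $\varpi$ contributes the rate
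\[
C\alpha\Big(\frac{|k_2|\log\tau}{L}+1\Big)\le\frac14\nu|\xi|^2+\frac{C\alpha^2\log^2\tau}{\nu L^2}+C\alpha\le\frac14\nu|\xi|^2+\frac1\tau.\qedhere
\]
\end{proof}

We call a $\nu$-dependent field \emph{localized} if it lies in a fixed finite set of sectors and, for each $\beta>0$, there is $C$ with
\[
\sup_{t\le2\tau}\big\|e^{\beta(|n|+L|\eta|)}\hat V\big\|_{L^2}\le\tau^C.
\]
This class is closed under $\cQ$. If the data and the source in \eqref{eq:lin} are localized, then so is the solution. To see this, repeat the last proof with the extra weight $e^{\beta(|n|+L|\eta|)}$, which changes by a bounded factor under the shifts. In a fixed sector the transport term is bounded directly, since $\alpha|k_2|\les R/\tau$. Gronwall's inequality then costs only $e^{CR}=\tau^{CA}$.

Because $e^{-R^2}=O(\tau^{-\infty})$, a localized field is $O(\tau^{-\infty})$, in all the norms we use, outside the \emph{box}
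\[
|n|+L|\eta|\le R^2.
\]
In the box we have $|\eta|\le\min(1,|\xi|)$, $|k|\les\tau$, $|\xi|\les\tau R^2$ and $\varpi\les\Omega^{2C_1}$. We measure localized fields by
\[
\tn V=L^{-1/2}\big\||\hat V|_*\big\|_{L^2}.
\]
The box has measure $O(R^4/L)$ in each sector. So Cauchy--Schwarz and \eqref{eq:Q} give, for localized fields and up to errors $O(\tau^{-\infty})$,
\begin{equation}\label{eq:locQ}
\big\|(1+|\eta|)\varpi|\hat V|_*\big\|_{L^1}\les\Omega^{2C_1}R^2\tn V,\qquad\tn{\cQ(V,\tilde V)}\les\Omega^2\tau R^4\,\tn V\,\tn{\tilde V}.
\end{equation}

\subsection{The model problem}

Fix $j\ne0$. Let $s=t/\tau\in[0,2]$ and $d_n=j^2+n^2s^2$. On pairs $\mathbf y=(w,h)\in L^2(\T)^2$, functions of $X_1$ with frequency variable $n$, define
\begin{align*}
\cL_j(s)\mathbf y&=\Big(-ij\,w\cos X_1-\frac{2jns}{d_n}\big[(sw-h)\sin X_1\big],\ \ -ij\,h\cos X_1\Big),\\
\cB_j(s)\mathbf y&=\Big(-\mathbf 1_{|n|\le R^2}\frac{2n^2s}{d_n}\,w,\ \ -w\Big).
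\end{align*}
The operator $\cL_j$ is uniformly bounded, and it is $C^1$ in norm on $(0,2]$. Also $\|\cB_j(s)\|\les1+\min(1/s,R^2)$.

\begin{lemma}\label{lem:spec}
Let $0<s\le2$. If $|j|\ge2$ or $s\le1$, the spectrum of $\cL_j(s)$ is imaginary. If $|j|=1$ and $s>1$, its spectrum off the imaginary axis consists of two algebraically simple eigenvalues $\pm\lambda(s)$, with $\lambda(s)>0$.
\end{lemma}

\begin{proof}
The operator is block triangular and its $h$ block is skew-adjoint, so it suffices to study the $w$ block. This block is $-ij\cos X_1$ plus an operator of order $-1$. Its spectrum off $i\R$ therefore consists of isolated eigenvalues with smooth generalized eigenfunctions. The substitution $\phi_n=d_n\hat w_n$ turns it into the linearized Euler operator at a Kolmogorov flow,
\[
(\mathcal M\phi)_n=-\frac{ij}2\big(\beta_{n-1}\phi_{n-1}+\beta_{n+1}\phi_{n+1}\big),\qquad\beta_n=1-\frac{s^2}{d_n}.
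\]
The same remarks apply to $\mathcal M$ on $\ell^2(\Z)$. The two operators thus have the same spectrum off $i\R$, with multiplicities.

For $n\ne0$ the numbers $\beta_n$ are positive and bounded below. In the variables $\sqrt{\beta_n}\phi_n$, the restriction of $\mathcal M$ to $n\ge1$ is $-i\mathcal J$. Here $\mathcal J$ is the symmetric Jacobi matrix with zero diagonal and off-diagonal entries $\frac j2\sqrt{\beta_n\beta_{n+1}}$. The same holds for $n\le-1$. Let $\mathfrak m$ be the spectral measure of $\mathcal J$ for the first basis vector $e_1$. It is even because the diagonal vanishes. For $\Re z\ne0$, the Schur complement of $z-\mathcal M$ at $n=0$ is
\[
z+\frac{j^2\beta_0\beta_1}2\int\frac{d\mathfrak m(r)}{z+ir}=z\Big(1+\frac{j^2\beta_0\beta_1}2\int\frac{d\mathfrak m(r)}{z^2+r^2}\Big).
\]
Its zeros are the eigenvalues, with multiplicity. Taking imaginary parts in the bracket shows that a zero has $z^2>0$. This in turn requires $\beta_0=1-s^2/j^2<0$, that is, $|j|=1$ and $s>1$.

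In that case the integral has negative derivative in $z^2$ and tends to $0$ at infinity. It remains to check that $\int r^{-2}d\mathfrak m=\infty$. Otherwise $\mathcal J\psi=e_1$ for some $\psi\in\ell^2$. The odd rows of this system force $\sqrt{\beta_{2n}}|\psi_{2n}|$ to be a nonzero constant, which is impossible.
\end{proof}

Set $\lambda=0$ on $[0,1]$ and $\Lambda(s)=\int_0^s\lambda$, so that $\Lambda(2)>0$. For $\mu\in[0,1]$, let $\cS_\mu(s,s')$ be the propagator of
\[
\partial_s\mathbf y=(\mu R\cL_j+\cB_j)\mathbf y.
\]

\begin{lemma}\label{lem:model}
As $R\to\infty$, uniformly in $\mu\in[0,1]$ and $0\le s'\le s\le2$,
\begin{equation}\label{eq:up}
\|\cS_\mu(s,s')\|\le e^{R(\Lambda(s)-\Lambda(s'))+o(R)}.
\end{equation}
For $j=1$ there is a unit vector $\mathbf y_0$, depending on $R$, such that $\|e^{\beta|n|}\mathbf y_0\|\le e^{C_\beta R}$ for all $\beta>0$ and
\begin{equation}\label{eq:down}
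\|\cS_1(2,0)\mathbf y_0\|\ge e^{R\Lambda(2)-o(R)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $\vartheta>0$. On $[0,\vartheta]$ and on $[1-\vartheta,1+\vartheta]$, Gronwall's inequality bounds the propagator by $R^Ce^{C\vartheta R}$. For $s_0$ in the closure of the remaining set, Lemma~\ref{lem:spec} and the spectral radius formula give
\[
\|e^{\mu r\cL_j(s_0)}\|\le C(s_0,\vartheta)\,e^{(\lambda(s_0)+\vartheta)r},\qquad r\ge0.
\]
By Duhamel's formula and Gronwall's inequality, on a neighborhood of $s_0$ independent of $R$ and $\mu$,
\[
\|\cS_\mu(s,s')\|\le C'(s_0,\vartheta)\,e^{R(\Lambda(s)-\Lambda(s')+3\vartheta(s-s'))}.
\]
A finite covering bounds $\|\cS_\mu(s,s')\|$ by $C_\vartheta R^Ce^{R(\Lambda(s)-\Lambda(s'))+C\vartheta R}$, which proves \eqref{eq:up}. The spectrum is imaginary for $s\le1$, so the same argument backward in time gives
\begin{equation}\label{eq:back}
\|\cS_1(0,1+\vartheta)\|\le C_\vartheta R^Ce^{C\vartheta R}.
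\end{equation}

Now let $j=1$ and $s\in[1+\vartheta,2]$. Let $\Pi(s)$ be the spectral projection for $\lambda(s)$, and let $\lambda_0>0$ be the minimum of $\lambda$ on this interval. Define
\[
\mathfrak p=\|\Pi\mathbf y\|^2,\qquad\mathfrak q=\int_0^\infty e^{-\lambda_0r}\|e^{r\cL_1(s)}(1-\Pi)\mathbf y\|^2\,dr.
\]
The operator $e^{r\cL_1}(1-\Pi)$ is a Cauchy integral over a fixed contour in $\Re z\le\lambda_0/4$. Hence both forms are $C^1$ in $s$, and $\mathfrak p+\mathfrak q\approx\|\mathbf y\|^2$. Along solutions with $\mu=1$,
\[
\partial_s\mathfrak p\ge2R\lambda\mathfrak p-C_\vartheta(\mathfrak p+\mathfrak q),\qquad\partial_s\mathfrak q\le R\lambda_0\mathfrak q+C_\vartheta(\mathfrak p+\mathfrak q).
\]
For large $R$ the cone $\mathfrak q<\mathfrak p$ is therefore invariant, and inside it $\partial_s\mathfrak p\ge(2R\lambda-2C_\vartheta)\mathfrak p$.

Choose a trigonometric polynomial $\mathbf y_1$ of norm one in the cone at $s=1+\vartheta$. Let $\mathbf y_0$ be the normalization of $\cS_1(0,1+\vartheta)\mathbf y_1$. By \eqref{eq:back},
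\[
\|\cS_1(2,0)\mathbf y_0\|\ge c_\vartheta R^{-C}e^{R\Lambda(2)-C\vartheta R}.
\]
We let $\vartheta\to0$ so slowly that \eqref{eq:down} holds and $\mathbf y_1$ has degree at most $R$. The operators $\cL_1$ and $\cB_1$ shift $n$ by at most one. So the propagator is bounded by $e^{C_\beta R}$, in both time directions, in the norm with weight $e^{\beta|n|}$. This gives the weighted bound on $\mathbf y_0$.
\end{proof}

\subsection{Sharp estimates for the linearized equation}

The amplitude of the secondary perturbation will be
\[
\theta(t)=\tau^{-2-\delta}e^{R(\Lambda(t/\tau)-\Lambda(2))}.
\]
Note that $e^{o(R)}=\tau^{o(1)}$, since $A$ is fixed.

\begin{lemma}\label{lem:sharp}
\textup{(a)} There is $C_3$, depending only on $\omega$ and $\chi$, such that the solution of \eqref{eq:lin} with zero data and a localized source satisfies
\[
\tn{V(t)}\le\tau^{o(1)}\int_0^t\frac{\theta(t)}{\theta(t')}\,\Omega(t')^{C_3}\,\tn{\cG(t')}\,dt'+O(\tau^{-\infty}).
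\]
\textup{(b)} There is a real localized solution $V^{(1)}$ of \eqref{eq:lin} with $\cG=0$, lying in the sectors $\pm1$, such that $\tn{V^{(1)}(t)}\le\tau^{o(1)}\theta(t)$. At some time $t_*\le2\tau$, its component $h$ in sector $1$ satisfies
\begin{equation}\label{eq:h}
L^{-1/2}\|h(t_*)\|_{L^2(|Y|\le L)}\ge\tau^{-2-3\delta/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Reduction to the model.} Let $j\ne0$. In the box,
\[
k=jk_*+O(R^2),\qquad\tau\kappa=|k_*|\big(n+O(\tau^{-1/3})\big),\qquad\xi_y=-|k_*|\big(ns+O(\tau^{-1/3})\big).
\]
Also $\tau\nu|\xi|^2\les\tau^{-\delta}R^4$ and $\tau\alpha k_2=jR$. Up to operators of norm $O(\tau^{-\delta})$ acting on $\mathbf y=(w,h)$, we may replace $\Phi$ by $\chi(Y/L)\cos X_1$, and $S/|k_*|$ by $\chi(Y/L)(sw-h)\sin X_1$. The last term on the left of \eqref{eq:lin} contributes $O(R^2/\tau)\mathbf y$ to $\partial_sh$. Hence localized solutions satisfy
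\begin{equation}\label{eq:red}
\partial_s\mathbf y=\big(\chi(Y/L)R\cL_j+\cB_j\big)\mathbf y+\mathcal E\mathbf y+\tau\cG_{\mathbf y}+O(\tau^{-\infty}),\qquad\|\mathcal E\|_{L^2\to L^2}\les\tau^{-\delta}R^4,
\end{equation}
where $\cG_{\mathbf y}$ consists of the $w$ and $h$ components of $\cG$. By incompressibility, $|\hat g|\les R^2|\hat{\mathbf y}|$ in the box. So it is enough to estimate $\mathbf y$.

\emph{Proof of (a).} For $j\ne0$ we apply \eqref{eq:up} for each $Y$, with $\mu=\chi(Y/L)$, and use Duhamel's formula. The term $\mathcal E\mathbf y$ is absorbed, because $\tau^{o(1)}\|\mathcal E\|\to0$.

For $j=0$ we have $k_2=0$, so $\Phi$ enters only the equation for $g$. In the box, \eqref{eq:basic} gives $|\kappa|/|\xi|\les1/(1+t)$. Up to $O(\tau^{-\infty})$, we obtain
\[
\frac d{dt}\|\mathbf y\|_{L^2}\les\frac{\|\mathbf y\|_{L^2}}{1+t}+L^{1/2}\tn\cG,\qquad\frac d{dt}\|g\|_{L^2}\les\frac{R\|\mathbf y\|_{L^2}}{1+t}+L^{1/2}\tn\cG.
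\]
The growth from time $t'$ is therefore at most $CR\,\Omega(t')^{C_3}$.

\emph{Proof of (b).} In sector $1$ we prescribe $\mathbf y(0)=\theta(0)\chi(Y/L)\mathbf y_0$ and determine $v_2$ by incompressibility. In sector $-1$ we take the complex conjugate. These data are localized. The upper bound follows as in (a). In the norm $L^{-1/2}\|\cdot\|_{L^2}$ we also get
\[
\mathbf y(s)=\theta(0)\chi(Y/L)\,\cS_{\chi(Y/L)}(s,0)\mathbf y_0+O\big(\tau^{-\delta+o(1)}\theta(\tau s)\big).
\]
By Duhamel's formula and \eqref{eq:up},
\[
\|\cS_\mu(2,0)-\cS_1(2,0)\|\le(1-\mu)e^{R\Lambda(2)+o(R)}.
\]
So \eqref{eq:down} persists for $\mu=\chi(Y/L)$ on an interval $|Y|\le L\tau^{-o(1)}$. Write $\|\cdot\|_L=L^{-1/2}\|\cdot\|_{L^2(|Y|\le L)}$ and $\theta_1=\tau^{-2-\delta}$. We have shown that
\begin{equation}\label{eq:ylow}
\|\mathbf y(2)\|_L\ge\tau^{-o(1)}\theta_1.
\end{equation}

Suppose that \eqref{eq:h} fails at all times. With $\varsigma=\tau^{-\delta/4}$, this means that $\|h\|_L\le\varsigma^2\theta_1$. Integrating the $h$ component of \eqref{eq:red} over $[2-\varsigma,2]$ gives $\|\int_{2-\varsigma}^2w\,ds\|_L\les\varsigma^2\theta_1$. Equation \eqref{eq:red} also gives $\|\partial_sw\|_L\le\tau^{o(1)}\theta_1$. It follows that $\|w(2)\|_L\le\varsigma\tau^{o(1)}\theta_1$, which contradicts \eqref{eq:ylow}.
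\end{proof}

\subsection{Proof of Theorem~\ref{thm:inst}}

We fix $A$ by
\begin{equation}\label{eq:A}
A\Lambda(2)=N+2C_1+C_3+3.
\end{equation}
For $t\le\tau$ we have $\theta(t)=\tau^{-2-\delta-A\Lambda(2)}$, and for $t\ge\tau$ we have $\Omega\le4$. Hence
\begin{equation}\label{eq:thetaOm}
\Omega^{2C_1+C_3+2}\,\theta\les\tau^{-2-\delta}\qquad\text{on }[0,2\tau].
\end{equation}
Take $u_{\rm in}=\bar U(0)+V^{(1)}(0)$. By the condition on $\delta$,
\[
\|u_{\rm in}\|_{H^N}\les L^{1/2}\big(\alpha+\tau^{N+1+o(1)}\theta(0)\big)=\tau^{-2+2\delta+o(1)}=o(\nu^\gamma).
\]

\subsubsection{The approximate solution}

For $i\ge2$, let $V^{(i)}$ solve \eqref{eq:lin} with zero data and source $\sum_{0<l<i}\cQ(V^{(l)},V^{(i-l)})$. Each $V^{(i)}$ is real and localized. We claim that
\begin{equation}\label{eq:Vi}
\tn{V^{(i)}(t)}\le\tau^{-(i-1)\delta+o(1)}\theta(t).
\end{equation}
This holds for $i=1$. If it holds below $i$, then by \eqref{eq:locQ} the source has norm at most $\Omega^2\tau^{1-(i-2)\delta+o(1)}\theta^2$. Lemma~\ref{lem:sharp}(a) and \eqref{eq:thetaOm} then give \eqref{eq:Vi}.

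For a fixed integer $J$, put
\[
V^a=\sum_{i\le J}V^{(i)},\qquad\cG_{\rm res}=\sum_{i,l\le J,\ i+l>J}\cQ(V^{(i)},V^{(l)}).
\]
From \eqref{eq:locQ}, \eqref{eq:thetaOm} and \eqref{eq:Vi} we obtain
\begin{equation}\label{eq:Va}
\Omega^2\big\|(1+|\eta|)\varpi|\hat V^a|_*\big\|_{L^1}\le\tau^{-2-\delta+o(1)},\qquad\|\cG_{\rm res}\|_\varpi\le\tau^{-J\delta}.
\end{equation}

\subsubsection{The remainder}

Let $U$ be the exact solution and $r=U-\bar U-V^a$. Then $r(0)=0$, and $r$ solves \eqref{eq:lin} with source
\[
\cQ(V^a,r)+\cQ(r,V^a)+\cQ(r,r)+\cG_{\rm res}.
\]
We apply Lemma~\ref{lem:rough}. In \eqref{eq:Q} we put the factor $|\xi|$ on the test function, and we use $|\eta|\le|\eta|^{1/2}(|\eta'|^{1/2}+|\eta''|^{1/2})$.

Since $\varpi(\zeta)\les\varpi(\zeta')\varpi(\zeta'')$, Young's inequality and \eqref{eq:Va} bound the contribution of the first two source terms by
\[
\tau^{-2-\delta+o(1)}\Big(\||\xi|r\|_\varpi\|r\|_\varpi+\tau\|(1+|\eta|)^{1/2}r\|_\varpi^2\Big)\le\tau^{-\delta/2+o(1)}\|\fd^{1/2}r\|_\varpi^2.
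\]
Here we used $|\xi|^2\les\tau^{3+\delta}\fd$ and $1+|\eta|\les\tau\fd$.

The exponential factor of $\varpi$ is submultiplicative. Its polynomial factor $\varpi_0$ satisfies $\varpi_0^{-2}*\varpi_0^{-2}\les\tau^2\varpi_0^{-2}$. So $L^2$ with weight $\varpi$ is a convolution algebra with constant $O(\tau)$. Since $\Omega\les\tau$, the term $\cQ(r,r)$ contributes at most $C\tau^7\|r\|_\varpi\|\fd^{1/2}r\|_\varpi^2$.

As long as $\|r\|_\varpi\le\tau^{-8}$, all these terms are absorbed, and
\[
\frac d{dt}\|r\|_\varpi^2\le\frac{C_2R}\tau\|r\|_\varpi^2+2\tau^{-J\delta}\|r\|_\varpi.
\]
Thus $\|r\|_\varpi\le2\tau^{1+C_2A-J\delta}$. We choose $J$ with $J\delta\ge C_2A+10$. The weight $\varpi$ controls the $H^2$ norm. By continuity, the solution is smooth on $[0,2\tau]$ and $\|r\|_\varpi\le\tau^{-8}$ there.

\subsubsection{Conclusion}

By \eqref{eq:Vi} and the bound on $r$, we have $\tn{V-V^{(1)}}\le\tau^{-2-2\delta+o(1)}$. So \eqref{eq:h} holds for $V$, up to a factor $1/2$. The part of $\partial_{X_2}U_1$ in sector $1$ is $iK|k_*|h$, and different sectors are orthogonal for each $Y$. Therefore
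\[
\|\partial_{X_2}U_1(t_*)\|_{L^2(|Y|\le L)}\ges L^{1/2}\tau^{-3\delta/2}=\tau^{\delta/2},\qquad\|\partial_{X_2}U_1(t_*)\|_{L^\infty}\ges\tau^{-3\delta/2}.
\]
Recall that $\tau\approx\nu^{-1/(3+\delta)}$. For small $\nu$ these bounds exceed $\nu^{-\delta/7}$ and $\nu^{\delta/2}$ respectively, and $t_*\le2\tau\le\nu^{-1/3}$.\qed

\begin{thebibliography}{99}\small

\bibitem{BT} D. Barkley and L. S. Tuckerman. Computational study of turbulent laminar patterns in Couette flow. \emph{Phys. Rev. Lett.} 94, 2005.

\bibitem{BGM} J. Bedrossian, P. Germain, and N. Masmoudi. On the stability threshold for the 3D Couette flow in Sobolev regularity. \emph{Ann. of Math.} 185, 2017.

\bibitem{BGMrev} J. Bedrossian, P. Germain, and N. Masmoudi. Stability of the Couette flow at high Reynolds numbers in two dimensions and three dimensions. \emph{Bull. Amer. Math. Soc.} 56, 2019.

\bibitem{BGM1} J. Bedrossian, P. Germain, and N. Masmoudi. Dynamics near the subcritical transition of the 3D Couette flow I: Below threshold case. \emph{Mem. Amer. Math. Soc.} 266, 2020.

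\bibitem{BGM2} J. Bedrossian, P. Germain, and N. Masmoudi. Dynamics near the subcritical transition of the 3D Couette flow II: Above threshold case. \emph{Mem. Amer. Math. Soc.} 279, 2022.

\bibitem{CWZ} Q. Chen, D. Wei, and Z. Zhang. Transition threshold for the 3D Couette flow in a finite channel. \emph{Mem. Amer. Math. Soc.} 296, 2024.

\bibitem{Cop} W. A. Coppel. \emph{Dichotomies in Stability Theory}. Lecture Notes in Math. 629, Springer, 1978.

\bibitem{CZDZW} M. Coti Zelati, A. Del Zotto, and K. Widmayer. Stability of viscous three-dimensional stratified Couette flow via dispersion and mixing. arXiv preprint, 2024.

\bibitem{CC} A. D. D. Craik and W. O. Criminale. Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations. \emph{Proc. Roy. Soc. London A} 406, 1986.

\bibitem{EP} T. Ellingsen and E. Palm. Stability of linear flow. \emph{Phys. Fluids} 18, 1975.

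\bibitem{FSV} S. Friedlander, W. Strauss, and M. Vishik. Nonlinear instability in an ideal fluid. \emph{Ann. Inst. H. Poincar\'e C} 14, 1997.

\bibitem{Gre} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53, 2000.

\bibitem{Liss} K. Liss. On the Sobolev stability threshold of 3D Couette flow in a uniform magnetic field. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{MZ} N. Masmoudi and W. Zhao. Stability threshold of two-dimensional Couette flow in Sobolev spaces. \emph{Ann. Inst. H. Poincar\'e C} 39, 2022.

\bibitem{MS} L. D. Meshalkin and Ya. G. Sinai. Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid. \emph{J. Appl. Math. Mech.} 25, 1961.

\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy, and T. A. Driscoll. Hydrodynamic stability without eigenvalues. \emph{Science} 261, 1993.

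\bibitem{WXZ} F. Wang, L. Xu, and Z. Zhang. The stability threshold for 3D MHD equations around Couette with rationally aligned magnetic field. \emph{SIAM J. Math. Anal.} 58, 2026.

\bibitem{WZ} D. Wei and Z. Zhang. Transition threshold for the 3D Couette flow in Sobolev space. \emph{Comm. Pure Appl. Math.} 74, 2021.

\bibitem{WZ2} D. Wei and Z. Zhang. Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow. \emph{Tunis. J. Math.} 5, 2023.

\end{thebibliography}

\end{document}
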